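\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}{\z@}{2ex}{-1ex}{\normalsize\bfseries}}
\makeatother
\numberwithin{equation}{subsection}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{conj}{Conjecture}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\mc}{\mathcal}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\sw}{sw}
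\DeclareMathOperator{\dt}{dt}
\DeclareMathOperator{\length}{length}

\begin{document}
\title{On the rationality of Artin representations in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Serre attached a class function $a_G$ to a finite group $G$ acting with an isolated fixed point on a regular local ring $A$. Let $k$ be the residue field, of characteristic $p>0$. We show that $a_G$ is the character of a representation which can be realized over $\Q_\ell$ for every $\ell\neq p$, over $W(k)[1/p]$, and, when $\dim A$ is even, over $\R$. The ring may have equal or mixed characteristic. The rationality over $W(k)[1/p]$ was conjectured by Abe.
\end{abstract}

\section*{Introduction}
Let $A$ be a regular local ring of dimension $d$, with maximal ideal $\m$ and residue field $k$ of characteristic $p>0$. Consider an action of a finite group $G$ on $A$, and write $I_\sigma$ for the ideal generated by all $\sigma(a)-a$. Throughout, we impose Serre's hypotheses:
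\begin{itemize}
\item $A^G$ is noetherian, and $A$ is a finite $A^G$-module;
\item $A^G\to k$ is surjective;
\item $i(\sigma):=\length(A/I_\sigma)$ is finite whenever $\sigma\neq1$.
\end{itemize}
The \emph{Artin character} $a_G$ is the function on $G$ which equals $-i$ away from $1$ and whose values add up to $0$. For a field $F$ of characteristic $0$, we call $a_G$ \emph{$F$-rational} if it is the character of a representation of $G$ over $F$. There are two conjectures on this notion.

\begin{conj}\leavevmode
\begin{enumerate}
\item {\normalfont(Serre \cite[\S6]{S1})} $a_G$ is $\Q_\ell$-rational for every prime $\ell\neq p$.
\item {\normalfont(Abe \cite[3.2]{A})} If $k$ is perfect, $a_G$ is $W(k)[1/p]$-rational.
\end{enumerate}
\end{conj}

\noindent
We prove both, and we also treat the real place. Let $k_0$ be the algebraic closure of $\F_p$ in $k$, and $r_G$ the regular character.

\begin{thm}
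Let $A$ be of equal or mixed characteristic.
\begin{enumerate}
\item\label{m1} $a_G$ is $\Q_\ell$-rational for every $\ell\neq p$. More precisely, $a_G-r_G+1$ is the character of a projective $\Z_\ell[G]$-module.
\item\label{m2} $a_G$ is $W(k_0)[1/p]$-rational.
\item\label{m3} If $d$ is even, $a_G$ is $\R$-rational. If in addition $p=2$, or $G$ is a $p$-group, or $k_0=\F_p$, then $a_G$ is $\Q$-rational.
\item\label{m4} Suppose that $p$ is odd or $d$ is even. Modulo virtual characters of representations over $\Q$, the character $a_G$ depends only on the semisimplification of the $k[G]$-module $\m/\m^2$.
\end{enumerate}
\end{thm}

Rationality over $\R$ can fail in every odd dimension, and rationality over $\Q_p$ can fail in even dimension too (cf.\ \ref{examples}).

For $d=1$, assertion \ref{m1} is due to Artin, Serre and Swan (cf.\ \cite[\S19]{S3}), and the second conjecture is a theorem of Fontaine \cite{Fo}. For $d=2$, Serre's conjecture was proved in equal characteristic in \cite{KSS}. After a special case in \cite{Ab}, Kato and Saito \cite{KS2} showed that $a_G$ is a character for every two-dimensional $A$. Abe \cite{A} proved Serre's conjecture in equal characteristic in all dimensions. We know of no earlier result on \ref{m2}--\ref{m4} for $d\geq2$.

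Here is the plan of the proof. As in \cite{KSS} and \cite{A}, we realize $a_G$ by the total dimension of vanishing cycles. In \S\ref{s1} we deform $A$, keeping $a_G$, into an isolated singularity over the Witt vectors of a finite field. From then on only mixed characteristic occurs. In \S\ref{s2} we prove, for $p$-groups, the trace formula proposed in \cite[Conj 5.1]{KSS}. It is an equivariant counterpart of the Deligne--Milnor formula, which Beraldo and Pippi \cite{BP} proved by other methods. We deduce it from the global results of \cite{KS1,KS2}. The difficulty is that a compactification has unwanted fixed points. We remove them by a finite cover which is \'etale over the given point, constructed with the localization theorem of Thomason and Neeman.

For a $p$-group, Schur indices can be nontrivial only when $p=2$, and then one has to show that certain conductors are even. This is done in \S\ref{s3}, using duality for vanishing cycles, a computation of their determinant, and Serre's theorem \cite{S2} on real characters. In \S\ref{s4} we pass to arbitrary groups. The remaining conditions concern primes other than $p$, and they are read off from the artinian rings $A/I_\sigma$.

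\subsection*{Conventions}\mbox{}
\begin{itemize}
\item We assume $G\neq1$, and put $\Omega:=\m/\m^2$. The letter $\ell$ denotes a prime different from $p$.
\item An action is \emph{free} at a point if no $\sigma\neq1$ fixes a geometric point above it. A \emph{trace} in a $G$-module is an element of the form $\sum_\sigma\sigma(b)$.
\item $R_F(G)$ is the group of virtual characters of representations over $F$. We write $H^*$ for the alternating sum of cohomology groups.
\end{itemize}

\section{Construction of an arithmetic model}\label{s1}

\subsection{}\label{basic}
Since $A=A^G+\m$, the rule $a\mapsto\sigma(a)-a$ induces a $k$-linear surjection
\[
D_\sigma\colon\Omega\to I_\sigma/\m I_\sigma .
\]
For $\sigma\neq1$ it is bijective, because $I_\sigma$ needs at least $d$ generators. Thus $I_\sigma$ is generated by a regular sequence. Suppose that the order of $\sigma\ne1$ is prime to $p$. A $\sigma$-invariant vector of $\Omega$ lifts to an invariant element of $\m$, so it is killed by $D_\sigma$. Hence $\sigma-1$ is bijective on $\Omega$, and $i(\sigma)=1$. As $I_{\sigma^j}\subset I_\sigma$, we conclude that \emph{$i(\sigma)=1$ unless the order of $\sigma$ is a power of $p$}.

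Let $A'$ be a complete local flat $A^G$-algebra whose maximal ideal is generated by that of $A^G$, and whose residue field is the perfect closure of $k$ [EGA $0_{\rm III}$, 10.3.1]. Passing to $A\otimes_{A^G}A'$ changes neither $i$, nor $k_0$, nor the Brauer character of $\Omega$. So we assume from now on that $A$ is complete and $k$ is perfect. Then $A$ is a $W(k)$-algebra, and $G$ acts $W(k)$-linearly.

\subsection{}\label{deform}
Let $R$ be a complete regular local ring with an action of $G$. Let $f\in R^c$ be a column vector whose entries are part of a regular system of parameters and generate a $G$-stable ideal $J$. Choose matrices with $\sigma(f)=M_\sigma f$. Evaluation at $f$ identifies $\mc N:=\Hom_R(J,R/J)$ with $(R/J)^c$, and the action becomes $\sigma*v=M_\sigma^{-1}\sigma(v)$. The next lemma is a Newton iteration in the manner of \cite{El}.

\begin{lem}
Let $a\in R\setminus J$ be a trace, and let $\nu\in R^c$ represent an element of $\mc N^G$. There is $\tilde f\in R[[u]]^c$ which generates a $G$-stable ideal and satisfies $\tilde f\equiv f+au\nu \bmod u^2$.
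\end{lem}
\begin{proof}
For each $j\geq2$ we construct $f'\equiv f$ and $M'_\sigma\equiv M_\sigma$ modulo $au$ such that
\[
\sigma(f')-M'_\sigma f'=a^2u^je_\sigma\quad\text{with }e_\sigma\in R[[u]]^c .
\]
For $j=2$, write $\sigma(\nu)-M_\sigma\nu=Q_\sigma f$, and take $f'=f+au\nu$, $M'_\sigma=M_\sigma+auQ_\sigma$.

Suppose the data are given for $j$. The ring $R[[u]]/(f')$ is regular, and $a^2u^j$ is nonzero in it. Computing $\sigma\tau(f')$ in two ways, we therefore get $e_{\sigma\tau}\equiv\sigma(M'_\tau)e_\sigma+\sigma(e_\tau)\bmod(f')$. This says that $M_\sigma^{-1}e_\sigma \bmod (J,u)$ is a $1$-cocycle with values in $\mc N$. Being a trace, $a$ kills $H^1(G,\mc N)$. Hence there are $\mu\in R^c$ and new matrices $Q_\sigma$ with
\[
\sigma(\mu)-M'_\sigma\mu\equiv ae_\sigma+Q_\sigma f' \pmod{au}.
\]
Then $f'-au^j\mu$ and $M'_\sigma-au^jQ_\sigma$ are data for $j+1$. Pass to the $u$-adic limit.
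\end{proof}

\subsection{}\label{model}
The following sharpens the algebraization step of \cite[Lem 5.3]{KSS}.

\begin{prop}
Assume $d\geq2$. There are a finite field $\kappa$ of characteristic $p$, an affine flat $W(\kappa)$-scheme $X$ of finite type with an action of $G$, and a fixed point $x\in X(\kappa)$ such that:
\begin{itemize}
\item $\mc O_{X,x}$ is regular of dimension $d$, and has the same function $i$ as $A$;
\item $X\setminus\{x\}$ is smooth over $W(\kappa)$, and $G$ acts freely on it.
\end{itemize}
If $p=2$ and $\F_4\not\subset k$, we may take $[\kappa:\F_2]$ odd.
\end{prop}
\begin{proof}
We first deform. Let $x_1,\dots,x_d$ generate $\m$. Sending $z_{j,\tau}$ to $\tau(x_j)$ gives an equivariant surjection $R:=W(k)[[z_{j,\tau}]]\to A$, whose kernel is generated by some $f\in R^c$ as in \ref{deform}. The action on the punctured spectrum of $A$ is free, so traces generate both $A$ and $\mc N$ there. Choose traces $a_1,\dots,a_r\in R\setminus J$ and $\nu_1,\dots,\nu_r\in\mc N$ such that the $a_j\nu_j$ generate $\mc N$ on the punctured spectrum. Apply Lemma \ref{deform} $r$ times; at each step $\nu_j$, being a trace, lifts to an invariant element of the new normal module. We obtain $\tilde f$ over $R':=R[[u_1,\dots,u_r]]$, generating a $G$-stable ideal, with $\tilde f\equiv f\bmod(u)$ and $\partial\tilde f/\partial u_j\equiv a_j\nu_j\bmod (f,u)$. Let $\mathfrak j$ be the ideal of $c\times c$ minors of $\partial\tilde f/\partial(z,u)$. Then:
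\begin{itemize}
\item[(a)] $(\tilde f,u)$ is part of a regular system of parameters;
\item[(b)] $R'/(\tilde f,u,\mathfrak j)$ has finite length;
\item[(c)] $R'/(\tilde f,u,\sigma(z)-z)$ has length $i(\sigma)$ for $\sigma\neq1$.
\end{itemize}
Let $\n$ be the maximal ideal of $R'$. By Nakayama's lemma, these properties are detected by the lengths of the above quotients modulo finitely many powers of $\n$.

Next we algebraize. Let $t$ be the list consisting of the $u_j$ and, for each $j$, the elementary symmetric polynomials in $(z_{j,\tau})_\tau$. The ring $\Z[z,u]$ is finite free over $\Z[t]$, and $G$ acts $\Z[t]$-linearly. So the relations $\sigma(\tilde f)=M_\sigma\tilde f$, with $\tilde f$ and $M_\sigma$ as unknowns, form a polynomial system over $\Z[t]$ with a solution in $W(k)[[t]]$. The map $\Z[t]\to W(k)[[t]]$ is regular. By Popescu's theorem \cite{Po}, the solution factors through a smooth $\Z[t]$-algebra $C$.

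Fix a large $N$. The image of $C$ modulo $(p,t)^N$ has coefficients in $W(k')$, where $k'\subset k$ is the perfection of a finitely generated subring. The lengths above are lengths of cokernels of matrices over $W_N(k')$. Enlarge $k'$ so that these matrices can be put in Smith normal form over $W_N(k')$. The lengths are then preserved by any homomorphism $k'\to\kappa$ to a finite field. If $p=2$ and $\F_4\not\subset k$, the constant field of $k'$ has odd degree, and the Lang--Weil estimate provides such a $\kappa$ of odd degree. Since $C$ is smooth, the map $C\to W(\kappa)[t]/(p,t)^N$ lifts to an \'etale neighborhood of the origin. The new solution defines an affine $G$-scheme $\mc X$ of finite type over $W(\kappa)$, with a fixed point $x$ at which (a)--(c) hold.

Finally we cut. Let $B\subset\mc X$ be the union of the non-free locus and the zero locus of $\mathfrak j$. By (b) and (c), $x$ is isolated in $B\cap\{u=0\}$. Choose algebra generators of $\mc O(\mc X)^G$ vanishing at $x$. For large $N$, let $h_1,\dots,h_r$ be linear combinations of the monomials of degrees $N$ and $N+1$ in these generators, and put $X:=\{u_j=h_j\}$. By Nakayama's lemma, $X$ is regular of dimension $d$ at $x$, has the required function $i$, and meets $B$ near $x$ only in $x$. The monomials define an unramified map from the smooth variety $(\mc X\setminus B)_\kappa$ to a projective space. By Bertini's theorem, $(X\setminus B)_\kappa$ is smooth of dimension $d-1$ for general $h_j$, which exist after an extension of $\kappa$ of odd degree. In particular $p\neq0$ in $\mc O_{X,x}$. The generic fiber is regular near $x$, hence smooth. It remains to shrink $X$.
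\end{proof}

\section{Artin character and vanishing cycles}\label{s2}
In \S\S\ref{s2}--\ref{s3}, $G$ is a $p$-group, $d\geq2$, and $n:=d-1$. Let $S:=\Spec W(\ov\kappa)$, with closed point $s$ and function field $K$, and put $\Gamma:=\Gal(\ov K/K)$. We now write $X$ for the connected component through $x$ of the base change to $S$ of the scheme in \ref{model}. The vanishing cycles of $\Q_\ell$ at $x$ are concentrated in degree $n$ (cf.\ \cite{I2}); call this space $\Phi$.

\subsection{}\label{dtdef}
Let $H$ be a virtual $\ell$-adic representation of $\Gamma\times G$. For an irreducible character $\chi$ of $G$, put $H_\chi:=\Hom_G(\chi,H)$ and $\dt H_\chi:=\dim H_\chi+\Sw H_\chi$. We get two virtual characters of $G$,
\[
\sw(H):=\sum_\chi(\Sw H_\chi)\,\chi,\qquad \dt(H):=\sum_\chi(\dt H_\chi)\,\chi ,
\]
whose formation commutes with restriction to subgroups. If $\Tr(\gamma\sigma;H)=0$ for all $\gamma\in\Gamma$, then $\sum_\chi\chi(\sigma)[H_\chi]=0$ by linear independence of characters, and so $\sw(H)(\sigma)=0$.

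\subsection{}\label{KS}
Let $V$ be a regular quasi-projective $S$-scheme, either flat over $S$ or lying over $s$, with a free action of $G$. For $\sigma\neq1$, Kato and Saito define the localized intersection product of the graph of $\sigma$ with the logarithmic diagonal \cite[\S5]{KS2}; over $s$ it is the product of \cite[\S3]{KS1}. It is a $0$-cycle class with rational coefficients on the boundary of a compactification of $V$. Their tameness condition on the generic fiber holds because $K$ has characteristic $0$. Let $j_V(\sigma)$ be the degree of this class. We use the following results of theirs.
\begin{itemize}
\item[(K1)] If $V_1\subset V$ is a $G$-stable regular closed subscheme, then $j_V=j_{V\setminus V_1}+j_{V_1}$. This is the excision formula \cite[Thm 6.2.2]{KS2}.
\item[(K2)] If $V$ lies over $K$, then $j_V(\sigma)=-\sw\bigl(H^*_c(V_{\ov K},\Q_\ell)\bigr)(\sigma)$. This is the conductor formula \cite[(0.1)]{KS2} for the sheaves on $V/G$ attached to representations of $G$. If $V$ lies over $s$, then $j_V(\sigma)=\Tr(\sigma;H^*_c(V,\Q_\ell))$ \cite[\S3.2]{KS1}.
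\item[(K3)] Let $V$ be dense and open in a projective flat $G$-scheme $X'$ over $S$. The class is supported on the fixed locus of $\sigma$ in $X'$. If $y\in X'_s$ is fixed by $\sigma$, isolated in $X'\setminus V$, and regular on $X'$, its component at $y$ has degree $\length(\mc O_{X',y}/I_\sigma)-1$. This is the computation by which \cite[\S7.2]{KS2} relates Swan classes to Serre's conjecture; compare \cite[Lem 3.4.14]{KS1}.
\end{itemize}

\subsection{}\label{module}
Suppose that $G$ is cyclic, of order $g$. Let $\ov X$ be an integral projective $G$-scheme over $S$ containing $X$ as an open subscheme. Its non-free locus has the form $\{x\}\sqcup Z$. Fix a closed point $z\in Z$, let $R$ be the semilocal ring of $\ov X$ at $\{x\}\cup Gz$, and let $\mc A:=R\rtimes G$ be the twisted group ring. The subscripts $x$ and $z$ denote localization at the two maximal ideals of $R^G$.

\begin{lem}
There are a finite $\mc A$-module $E$, a positive multiple $m$ of $g$, and $b\geq0$ such that
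\[
E_x\cong R_x^m\oplus\mc A_x^b,\qquad E_z\cong\mc A_z^{b+m/g}.
\]
\end{lem}
\begin{proof}
Let $U$ be the punctured spectrum of $R_x^G$. By Galois descent, $\mc A_x$-modules over $U$ are the same as $\mc O_U$-modules. The module $R_x$ corresponds to $\mc O_U$, and $\mc A_x$ to a vector bundle of rank $g$ whose class $\rho\in K_0(U)$ satisfies $\rho^2=g\rho$. Classes of rank $0$ are nilpotent, so $0=(g-\rho)^e=g^e-g^{e-1}\rho$ for some $e\geq1$. Put $m:=g^e$.

We apply the localization theorem of Thomason and Neeman (\cite[Thm 2.1]{Ne}, \cite[\S2]{Th}). It says that a perfect complex on $U$ extends to a perfect complex over $\mc A_x$ as soon as its class in $K_0$ does. It also says that the extension can be chosen so that a given morphism, over $U$, to a complex of $\mc A_x$-modules extends as well. Hence there are a perfect complex $P$ over $\mc A_x$ and a morphism $P\to R_x^m$ whose cone $\mc K$ has cohomology of finite length.

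View $\mc K$ as a complex of $\mc A$-modules, and take a resolution $Q\to\mc K$ by finite free $\mc A$-modules. Let $E$ be the cokernel of $Q^{-j-1}\to Q^{-j}$ for a large even $j$. Since $Q_z$ is acyclic, $E_z$ is projective. On the other hand, $G$ being cyclic, $R_x$ has a $2$-periodic free resolution whose even syzygies are $R_x$. As $P$ is perfect, Schanuel's lemma shows that $E_x$ and $R_x^m$ become isomorphic after adding projective modules.

Now $G$ is a $p$-group, so $\mc A_x$ is local, and $\mc A_z$ is a matrix algebra modulo its radical. Projective modules over either ring are thus determined by their rank over $R$. Adding a free $\mc A$-module to $E$, we obtain both isomorphisms.
\end{proof}

\subsection{}\label{cover}
We keep the assumption that $G$ is cyclic.

\begin{prop}
There is a finite surjective $G$-morphism $X'\to\ov X$, with $X'$ integral, which is \'etale over a neighborhood of $x$, has a $G$-fixed point above $x$, and is such that $G$ acts freely outside the fiber of $x$.
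\end{prop}
\begin{proof}
Fix $z$, and take $E$ as in Lemma \ref{module}. It is projective over $R$. Put $E':=R^m\oplus\mc A^b$ and $N:=g!$. We define two equivariant maps $E'\to\Sym^{\leq N}E$, one over $R_x$ and one over $R_z$.

Over $R_x$, identify $E'_x$ with $E_x$. This module has a basis permuted by $G$, and we send each basis vector $v$ to $v^N-v$.

Over $R_z$, the module $E_z$ has a basis $v_{j,\tau}$ $(1\leq j\leq b+m/g,\ \tau\in G)$ permuted freely by $G$. We send the standard basis of $\mc A_z^b$ to the $v_{j,\tau}^N$ with $j\leq b$. We send the basis of $R_z^m$ to the $m$ invariant polynomials
\[
e_r(v_{j,\bullet})^{N/r}-c_r\qquad(j>b,\ 1\leq r\leq g),
\]
where $e_r$ is the $r$-th elementary symmetric polynomial. The constants $c_r\in W(\ov\kappa)$ are chosen so that, for every zero of these polynomials over $\ov\kappa$, the coordinates $v_{j,\tau}$ $(\tau\in G)$ are pairwise distinct. This is possible since the locus with two equal coordinates has dimension $g-1$.

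By the Chinese remainder theorem, some $\varphi\in\Hom_{\mc A}(E',\Sym^{\leq N}E)$ is congruent to these two maps modulo the two maximal ideals of $R^G$. Put $R':=\Sym E/(\varphi(E'))$. Over each closed point of $\Spec R$, the parts of degree $N$ of the equations have no nontrivial common zero. Hence $R'$ is finite over $R$. It is \'etale over $R_x$ because $p\mid N$, and the origin is a $G$-fixed point above $x$. By the choice of the $c_r$, the action is free above $z$.

Let $X_z$ be the normalization of $\ov X$ in the generic fiber of $R'$. Over $R$ it maps equivariantly to $\Spec R'$, and over $R_x$ this map is an isomorphism. The action on $X_z$ is free over an open neighborhood of $z$. Finitely many such neighborhoods cover $Z$. Form the fiber product over $\ov X$ of the corresponding $X_z$, and let $X'$ be its irreducible component through a $G$-fixed point above $x$.
\end{proof}

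\subsection{}\label{milnor}
We return to an arbitrary $p$-group $G$.

\begin{thm}
For $\sigma\neq1$, we have $\dt(\Phi)(\sigma)=(-1)^d\,i(\sigma)$.
\end{thm}
\begin{proof}
We may assume that $\sigma$ generates $G$. Take $X'$ as in \ref{cover}. Let $\Sigma$ be the fiber of $x$, and let $m>0$ be the number of points of $\Sigma$ fixed by $\sigma$. Let $V$ be the smooth locus of $X'\setminus\Sigma$ over $S$. Then $X'\setminus V=\Sigma\sqcup B$, where $B$ is projective and carries a free action. Applying (K1) to $V_s\subset V$, and using (K2) and (K3), we get
\begin{equation}\label{glob}
m\,(i(\sigma)-1)=\Tr(\sigma;H_c^*(V_s))-\sw\bigl(H^*_c(V_{\ov K})\bigr)(\sigma).
\end{equation}
Compute $H^*_c(V_{\ov K})$ by the nearby cycles on $X'_s$ of the extension by zero of $\Q_\ell$. Cutting $X'_s$ into $V_s$, $\Sigma$ and $B_s$ gives
\[
H^*_c(V_{\ov K})=H^*_c(V_s)+\sum_{y\in\Sigma}\bigl(\Q_\ell+(-1)^n\Phi_y\bigr)+H ,
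\]
where $H$ is the cohomology of a constructible complex on $B_s$. Since $B_s$ is proper and $\sigma$ has no fixed point on it, the Lefschetz--Verdier formula gives $\Tr(\gamma\sigma;H)=0$ for all $\gamma\in\Gamma$. Applied to $X'_{\ov K}$ and $B_{\ov K}$, the same formula gives $\Tr(\sigma;H^*_c(V_{\ov K}))=0$. For $y$ fixed by $\sigma$, we have $\Phi_y\cong\Phi$ equivariantly. By \ref{dtdef},
\[
\Tr(\sigma;H^*_c(V_s))=-m-(-1)^nm\Tr(\sigma;\Phi),\qquad
\sw\bigl(H^*_c(V_{\ov K})\bigr)(\sigma)=(-1)^nm\,\sw(\Phi)(\sigma).
\]
Substitute in (\ref{glob}) and divide by $m$.
\end{proof}

\section{Parity of conductors}\label{s3}
In this section $p=2$ and $\ell=3$. The action of $\Gamma$ on $\Phi$ extends to the absolute Galois group $\Gamma_0$ of $W(\kappa)[1/2]$, in which $\Gamma$ is the inertia group.

\subsection{}\label{pair}
By the local monodromy theorem, $\Phi=\Phi^{\rm u}\oplus\Phi'$, where $\Gamma$ acts unipotently on $\Phi^{\rm u}$ and has no invariants in any subquotient of $\Phi'$. The following is the \'etale form of a familiar property of Milnor fibers (cf.\ \cite{I2}).

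\begin{lem}
There are perfect $\Gamma_0\times G$-equivariant pairings
\[
\Phi'\times\Phi'\to\Q_\ell(-n),\qquad \Phi^{\rm u}\times\Phi^{\rm u}\to\Q_\ell(-d).
\]
The first is $(-1)^n$-symmetric, and the second is $(-1)^d$-symmetric.
\end{lem}
\begin{proof}
Put $\Phi_c:=H^n_{\{x\}}(X_s,R\Psi\Q_\ell)$. Since nearby cycles commute with duality \cite[4.2]{I1}, cup product gives a perfect pairing $\langle\,,\rangle\colon\Phi_c\times\Phi\to\Q_\ell(-n)$. Let $X^\circ$ and $L$ be the punctured strict localizations of $X$ and $X_s$ at $x$. The kernel and cokernel of $\Phi_c\to\Phi$ are subquotients of the cohomology of $L$, on which $\Gamma$ acts trivially. So $\Phi'_c\cong\Phi'$, which gives the first pairing.

With torsion coefficients, the restriction $(R\Psi)_x\to R\Gamma(L)$ is represented by an equivariant surjection of differential graded algebras $C\to C_L$, with trivial action of $\Gamma$ on $C_L$. For $\gamma\in\Gamma$, the map $\gamma-1$ sends $C$ into the kernel. In the limit it induces the variation $\Var(\gamma)\colon\Phi\to\Phi_c$ of [SGA 7, Exp.\ XIII]. We have $(\gamma-1)(ab)=(\gamma-1)a\cdot b+\gamma a\cdot(\gamma-1)b$, and $(R\Psi)_x$ has no cohomology in degree $2n$. Therefore
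\begin{equation}\label{leib}
\langle\Var(\gamma)a,b\rangle+(-1)^n\langle\Var(\gamma)b,\gamma a\rangle=0\qquad(a,b\in\Phi).
\end{equation}
On $\Phi^{\rm u}$, write $\gamma=\exp(t_\ell(\gamma)\mathrm N)$, with $t_\ell$ the $\ell$-adic tame character. The relation $\Var(\gamma\gamma')=\Var(\gamma)\gamma'+\Var(\gamma')$ shows that
\[
\Var(\gamma)=v\circ\frac{\exp(t_\ell(\gamma)\mathrm N)-1}{\mathrm N}
\]
for a unique $v\colon\Phi^{\rm u}\to\Phi_c^{\rm u}(-1)$. By uniqueness, $v$ is equivariant. The term of (\ref{leib}) which is linear in $t_\ell(\gamma)$ says that $\langle va,b\rangle$ is $(-1)^{n+1}$-symmetric.

If $t_\ell(\gamma)$ generates $\Z_\ell(1)$, the Wang sequence reads
\[
H^n(X^\circ)\to\Phi^{\rm u}\xrightarrow{\Var(\gamma)}\Phi_c^{\rm u}\to H^{n+1}(X^\circ).
\]
Both ends vanish by absolute purity \cite{Fu}, because $0<n<n+1<2d-1$. So $v$ is bijective.
\end{proof}

\subsection{}\label{det}
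A character is called \emph{symplectic} if the representation carries an invariant nondegenerate alternating form. Such a representation has even dimension and trivial determinant.

\begin{prop}
If $\chi$ is an irreducible symplectic character of $G$, then $\Gamma$ acts trivially on $\det\Phi_\chi$.
\end{prop}
\begin{proof}
By \ref{pair}, the characters $\det\Phi_\chi$ and $\det\Phi^G$ of $\Gamma$ have order at most $2$, so we may work modulo $\ell$. Let $\Lambda$ be a finite field of characteristic $\ell$ over which $\chi$ is realized. Let $\pi\colon X\to Y:=X/G$ be the quotient, and $y:=\pi(x)$. Consider the virtual sheaf
\[
\mc F:=[\Hom_G(\chi,\pi_*\Lambda)]-\chi(1)[\Lambda].
\]
On the smooth $S$-scheme $Y\setminus\{y\}$ it is lisse, of rank $0$ and trivial determinant. Since $\chi(1)$ is even, $\delta:=\det R\Psi(\mc F)_y$ is the reduction of $\det\Phi_\chi$. We must show that $\delta=1$.

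We first reduce to a sheaf on a disc. Embed $Y$ in an affine space over $S$ with $y$ at the origin, and let $h\colon Y\to\mathbb A^1_S$ be a general linear form. A dimension count shows that $h$ has finitely many critical points on $Y_s\setminus\{y\}$. So, near $y$, the map $h$ is smooth outside a closed set $C\ni y$ which is quasi-finite over $S$. Let $T$ be the strict localization of $\mathbb A^1_S$ at $h(y)$, and let $\mc G$ be the derived direct image of $\mc F$ under $Y_{(y)}\to T$. Then $\delta=\det R\Psi(\mc G)_{h(y)}$. Let $D\subset T$ be a divisor, finite and flat over $S$, containing the image of $C_{(y)}$.

We use Deligne's theorem on vanishing cycles with quasi-finite support (see \cite[Prop 2.8]{Sa}). It shows that $\mc G$ is constructible and lisse outside $D$. It also shows that, at $z\in D_K$, the difference between the geometric generic stalk and the stalk at $z$ is the sum of the vanishing cycles of $\mc F$ at the points $w\in C_{(y)}$ above $z$. As a virtual representation of the Galois group of the local field at $z$, this difference therefore has the form
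\begin{equation}\label{loc}
\sum_w\Ind(\phi_w\otimes\mc F_w),\qquad \mc F_w\text{ unramified},\quad\dim\mc F_w=0,\quad\det\mc F_w=1 .
\end{equation}

Next we extend $\mc G$ to a projective line, by patching as in \cite{Ha}. Take a Galois cover of $T\setminus D$ trivializing the local systems which make up $\mc G$ there. Its restriction to $\ov\kappa((t))$ extends to a torsor on $\mathbb G_{m,\ov\kappa}$, under the same group, which is tame at $\infty$ \cite[1.4.1]{Ka}. Lift it to the formal completion of $\mathbb P^1_S\setminus\{0\}$, with tame ramification along $\infty$. Modulo each power of $2$, glue this lift to the normalization of the completion of $T$ in the given cover, and then algebraize. The result is a torsor on $\mathbb A^1_S\setminus D$, tame along $\infty$. It restricts to the given cover on $T\setminus D$, because completion does not change the finite \'etale covers of $T\setminus D$ \cite{El}. Thus $\mc G$ extends to $\mathbb A^1_S$.

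Pull this extension back by $t=u^e-1$, where $e$ is the ramification index at $\infty$, an odd number. By Abhyankar's lemma we get a virtual sheaf $\mc G'$ on $\mathbb P^1_S$, lisse outside the inverse image of $D$. The map is \'etale at the $e$ points of the special fiber above $t=0$. Hence
\[
\det H^*(\mathbb P^1_{\ov K},\mc G')=\delta^e=\delta\quad\text{on }\Gamma .
\]

Finally we compute the left side. By (\ref{loc}), the determinant of the generic stalk of $\mc G'$ is unramified on $\mathbb P^1_K$. It is thus a character of $\Gamma$, and it is trivial because $\mc G'$ is lisse along the section $\infty$. Let $\mc G''$ be the constant virtual sheaf of the same generic rank. Spread out $\mc G'_K$, with its local descriptions (\ref{loc}), over a finitely generated subring of $K$, chosen so that the ramification is tame, the cohomology is lisse, and the determinant remains trivial.

At a closed point of this base, the determinant of $-\mathrm{Frob}$ on the cohomology is given by Deligne's product formula modulo $\ell$ \cite[\S\S6--7]{De}. The local constant $\varepsilon_0$ of a representation of the form (\ref{loc}) is $1$, by inductivity in degree $0$ and the formula for unramified twists. That of an unramified representation depends only on its dimension and determinant. So $\mc G'$ and $\mc G''$ have the same local factors. They also have the same Euler characteristic, by tameness and (\ref{loc}). By Chebotarev's theorem, their cohomologies have the same determinant. For $\mc G''$ this is a Tate twist, which is trivial on $\Gamma$.
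\end{proof}

\subsection{}\label{parity}
We can now prove the required parity statements.

\begin{thm}
Let $\chi$ be an irreducible symplectic character of $G$. Then $\dt\Phi_\chi$ is even in each of the following cases:
\begin{enumerate}
\item $d$ is even;
\item $d$ is odd, $\chi$ takes rational values, and $[\kappa:\F_2]$ is odd.
\end{enumerate}
\end{thm}
\begin{proof}
Let $\rho$ be the representation of the Weil group underlying the Weil--Deligne representation of $\Phi'_\chi$. It has no inertia invariants, so $\dt\Phi_\chi=\dim\Phi^{\rm u}_\chi+a(\rho)$, where $a$ is the Artin conductor. Passing to $\chi$-parts reverses the signs of the pairings in \ref{pair}.

In the first case, $\Phi^{\rm u}_\chi$ is symplectic, hence of even dimension. The restriction $\rho|_\Gamma$ is orthogonal with finite image, and its determinant is trivial by \ref{det}. By Serre's theorem \cite{S2}, such a representation satisfies $a(\rho)\equiv a(\det\rho)\bmod 2$. So $a(\rho)$ is even.

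In the second case, $\chi$ is realized over $\Q_3$ (see the beginning of the proof of \ref{pgroup}), and $q:=\#\kappa$ is not a square in $\Q_3$. The determinant of the geometric Frobenius on $\Phi_\chi^{\rm u}$ lies in $\Q_3$, and its square is $q^{d\dim\Phi^{\rm u}_\chi}$. Hence $\dim\Phi^{\rm u}_\chi$ is even. For $a(\rho)$ we argue as Fr\"ohlich does for symplectic Gauss sums (cf.\ \cite{Fr}). The twist $\rho(n/2)$ is symplectic and defined over $\Q_3$. Let $\varepsilon\in\ov\Q_3$ be its local constant, for an additive character $\psi$ of level $0$ and the measure giving volume $1$ to the integers. Since the determinant is trivial, the formulas of \cite[\S5]{De} show that $\varepsilon^2=q^{a(\rho)}$, and that $\varepsilon$ is unchanged when $\psi$ is replaced by $\psi^c$ with $c\in\Z_2^\times$. The latter implies $\varepsilon\in\Q_3$. So $a(\rho)$ is even.
\end{proof}

\section{Rationality of Artin representation}\label{s4}

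\subsection{}\label{modreg}
Now $G$ and $d$ are arbitrary. Let $\ov R_F(G)$ be the group of functions on $G\setminus\{1\}$ obtained by restricting elements of $R_F(G)$. Induction and restriction are defined on these groups. If $\theta\in R_F(G)$ agrees with $-i$ away from $1$, then $a_G=\theta-\langle\theta,1\rangle r_G\in R_F(G)$. Moreover, for every irreducible $\chi$,
\[
\langle a_G,\chi\rangle=\frac1{|G|}\sum_{\sigma\neq1}i(\sigma)\bigl(\chi(1)-\operatorname{Re}\chi(\sigma)\bigr)\geq0 .
\]
By \cite[Prop 33]{S3}, it follows that \emph{$a_G$ is $F$-rational if and only if $i\in\ov R_F(G)$}. Put $F_0:=W(k_0)[1/p]$.

\subsection{}\label{pgroup}
We begin with $p$-groups.

\begin{prop}
If $G$ is a $p$-group, $a_G$ is $F_0$-rational. It is $\Q$-rational if $p$ is odd or $d$ is even.
\end{prop}
\begin{proof}
By Roquette's theorem \cite{Ro}, an irreducible character $\chi$ of $G$ has Schur index $1$ over $\Q$, unless $p=2$ and $\chi$ is symplectic. In that case its division algebra is $(-1,-1)_{\Q(\chi)}$, and $\Q(\chi)$ either is $\Q$ or contains $\sqrt2$. The algebra $(-1,-1)$ is split by $\Q_3$ and by $\Q_2(\sqrt2)$. For a perfect field $k'$ of characteristic $2$, it is split by $W(k')[1/2]$ if and only if $\F_4\subset k'$.

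Since $a_G$ takes rational values, it remains to prove that $a_G$ is a character and that, for $p=2$ and $\chi$ symplectic, $\langle a_G,\chi\rangle$ is even in two cases: when $d$ is even, and when $\Q(\chi)=\Q$ and $\F_4\not\subset k$.

For $d=0$ we have $a_G=r_G-1$. For $d=1$ the claims follow from Fontaine's theorem \cite{Fo} that $a_G$ is $W(k)[1/p]$-rational. Let $d\geq2$, and choose a model as in \ref{model}. By Theorem \ref{milnor} and \ref{modreg}, $a_G$ is a character which differs from $\pm\dt(\Phi)$ by an integer multiple of $r_G$. As $\chi(1)$ is even, Theorem \ref{parity} applies.
\end{proof}

\subsection{}\label{tame}
Let $H=P\rtimes H'$ be a subgroup of $G$, where $P\neq1$ is a cyclic $p$-group and $H'$ has order prime to $p$. The action of $H'$ on $P$ is given by a character $\omega\colon H'\to\F_p^\times$, which we identify with its Teichm\"uller lift. Put $H_0:=\ker\omega$. For $\sigma\in P\setminus\{1\}$, the ideal $I_\sigma$ is $H$-stable. Let $\theta_\sigma$ be the Brauer character of $H'$ on the semisimplification of $A/I_\sigma$, so that $\theta_\sigma(1)=i(\sigma)$.

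\begin{lem}\leavevmode
\begin{enumerate}
\item\label{t1} Let $\tau\in H'\setminus\{1\}$, and let $\lambda_1,\dots,\lambda_d$ be the lifts of its eigenvalues on $\Omega$. Then
\[
\theta_\sigma(\tau)=\prod_j\frac{1-\omega(\tau)\lambda_j}{1-\lambda_j}.
\]
In particular $\theta_\sigma=1$ on $H_0\setminus\{1\}$, and $i(\sigma)\bmod|H'|$ depends only on the Brauer character of $\Omega$, not on $\sigma$.
\item\label{t2} We have $\theta_\sigma\in R_{F_0}(H')$. If $p=2$, then $\theta_\sigma\in R_\Q(H')$. If $d$ is even, then $\omega^{-d/2}\theta_\sigma\in R_\R(H')$.
\item\label{t3} Let $\theta$ be a virtual character of $H'$ with $\theta=1$ on $H_0\setminus\{1\}$ and $\theta(1)\equiv i(\sigma)\bmod|H'|$. Put $\eta:=\operatorname{Inf}^H_{H'}\theta+\Ind_{H'}^H(1-\theta)$. Then $i-\eta\in\ov R_\Q(H)[1/p]$.
\end{enumerate}
\end{lem}
\begin{proof}
If $\tau\sigma\tau^{-1}=\sigma^w$, the isomorphism of \ref{basic} satisfies $\tau D_\sigma=D_\sigma(1+\sigma+\dots+\sigma^{w-1})\tau$. Filtering $\Omega$ by the powers of $\sigma-1$, we see that $I_\sigma/\m I_\sigma\cong\Omega\otimes\omega$ as $k[H']$-modules. Now $\Tor^A_j(A/I_\sigma,k)=\bigwedge^j(I_\sigma/\m I_\sigma)$. By d\'evissage of $A/I_\sigma$, the alternating sum of these modules has character $\theta_\sigma\cdot\sum_j(-1)^j[\bigwedge^j\Omega]$. Since $\lambda_j\neq1$ by \ref{basic}, the formula in \ref{t1} follows. Two virtual characters which agree away from $1$ differ by a multiple of $r_{H'}$, whence the congruence.

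Let us prove \ref{t2}. Every $k[H']$-module is defined over $k_0$ and lifts to $W(k_0)$, which gives the first claim. If $p=2$, then $\omega=1$, so $\theta_\sigma-1$ is a multiple of $r_{H'}$. Suppose that $p$ is odd and $d$ is even. The Gorenstein ring $B:=A/I_\sigma$ satisfies $\Tor_d^A(B,k)=\operatorname{soc}(B)\otimes\det\Omega$, so $H'$ acts on its socle by $\omega^d$. Averaging, we find a $W(k)$-linear map $\lambda\colon B\to W(k)[1/p]/W(k)$, nonzero on the socle, with $\lambda\circ\tau=\omega(\tau)^d\lambda$. Then $\lambda(bb')$ is a perfect symmetric invariant pairing on $B\otimes\omega^{-d/2}$. Let $L$ be a maximal totally isotropic $W(k)[H']$-submodule. By maximality, $L^\perp/L$ is killed by $p$. It is thus an orthogonal $k[H']$-module, and it lifts to an orthogonal representation in characteristic $0$. Therefore $\omega^{-d/2}\theta_\sigma=[L]+[L^\vee]+[L^\perp/L]$ is the character of an orthogonal representation, and such a representation is defined over $\R$.

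For \ref{t3}, write an element of $H\setminus\{1\}$ as $u\tau$ with $u\in P$ and $\tau\in H'$. The induced character takes the value $(1-\theta(\tau))\cdot\#(H/H')^{u\tau}$ there. The number of fixed cosets is $1$ if $\tau\notin H_0$, and $0$ if $\tau=1$. Hence $\eta(u\tau)=1=i(u\tau)$ for $\tau\neq1$, while $\eta(u)=\theta(1)$. So $i-\eta$ is supported on $P$. Its values are divisible by $|H'|$, and depend only on the order of the element. It is therefore a $\Z[1/p]$-linear combination of the characters $\Ind_{P'}^H1$ with $P'\subset P$.
\end{proof}

\subsection{Proof of Main theorem}\mbox{}\\
To show that a function lies in $\ov R_F(G)$, it suffices to show that it lies in $\ov R_F(G)\otimes\Z_{(q)}$ for every prime $q$.

Let $q=p$. By Dress's description of idempotents in the Burnside ring \cite{Dr}, the characteristic function of the set of $p$-elements of $G$ equals $\sum_Pn_P\Ind_P^G1$, with $P$ running over $p$-subgroups and $n_P\in\Z_{(p)}$. By \ref{basic},
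\[
i-1=\sum_Pn_P\Ind_P^G\bigl((i-1)|_P\bigr).
\]
Proposition \ref{pgroup} gives $i\in\ov R_{F_0}(G)\otimes\Z_{(p)}$, and $i\in\ov R_\Q(G)\otimes\Z_{(p)}$ if $p$ is odd or $d$ is even.

Let $q\neq p$. By Solomon's induction theorem \cite{So}, $1=\sum_Hn_H\Ind_H^G1$, where $n_H\in\Z_{(q)}$ and each $H$ is an extension of a $q$-group by a cyclic group of order prime to $q$. Thus $i=\sum_Hn_H\Ind_H^G(i|_H)$. Either $p\nmid|H|$ and $i|_H=1$, or $H$ is as in \ref{tame}. Applying Lemma \ref{tame} with $\theta=\theta_\sigma$, we get $i\in\ov R_{F_0}(G)\otimes\Z_{(q)}$, and $i\in\ov R_\Q(G)\otimes\Z_{(q)}$ if $p=2$. If $d$ is even, we apply it with $\theta=\omega^{-d/2}\theta_\sigma$ and get $i\in\ov R_\R(G)\otimes\Z_{(q)}$.

In view of \ref{modreg}, this proves \ref{m2}, and all of \ref{m3} except the case $k_0=\F_p$. For two actions with the same Brauer character of $\Omega$, the same $\theta$ can be used for both. Under the hypothesis of \ref{m4}, the difference of their functions $i$ then lies in $\ov R_\Q(G)\otimes\Z_{(q)}$ for all $q$. This proves \ref{m4}.

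The virtual character $a_G-r_G+1$ has rational values, and vanishes on $\ell$-singular elements by \ref{basic}. By \cite[Thm 37]{S3}, it is the character of a virtual projective $\Z_\ell[G]$-module. Its scalar product with a Brauer character $\phi$ is
\[
\frac1{|G|}\sum_{\sigma\neq1}(i(\sigma)-1)\bigl(\phi(1)-\operatorname{Re}\phi(\sigma)\bigr)\geq0,
\]
so each indecomposable projective occurs with nonnegative multiplicity. This proves \ref{m1}.

Finally, if $d$ is even and $k_0=\F_p$, then $a_G$ is rational over every completion of $\Q$. A Schur index over $\Q$ is the least common multiple of the local ones, so $a_G$ is $\Q$-rational.\qed

\section{Concluding remarks}

\subsection{}\label{examples}
The following examples show that the theorem is sharp in two respects. Let $(p,e)$ be $(3,2)$ or $(7,3)$, and $k=\F_{p^e}$. The extension of $k((t^{e^2}))$ generated by $t$ and a root of $y^p-y=t^{-e}$ is totally ramified with group $G=C_p\rtimes C_{e^2}$. On its valuation ring, $i(\sigma)=e+1$ for $\sigma$ of order $p$. Let $A$ be the completed tensor product of $d$ copies of this ring, with the diagonal action. Then $i(\sigma)=(e+1)^d$, and a faithful irreducible character $\chi$, which has degree $e$, satisfies
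\[
\langle a_G,\chi\rangle=e+\frac{(e+1)^d-1}{e}\equiv d\pmod e .
\]
The Schur index of $\chi$ over $\Q_p$ is $e$, because a primitive $e$-th root of unity is not an $e$-th power in $\F_p$. For $p=3$, the character $\chi$ is also symplectic. Taking $p=3$, we get in every odd dimension an Artin character which is neither $\R$-rational nor $\Q_p$-rational. Taking $p=7$ and $d=2$, we see that $a_G$ need not be $\Q_p$-rational in even dimension.

\subsection{}
Assertion \ref{m4} does not extend to $p=2$ and $d=1$. For the quaternion group of order $8$, the semisimplification of $\Omega$ is always trivial. Serre's example \cite{S1} is not $\Q$-rational, whereas an action obtained by base change from the residue field $\F_2$ is $\Q$-rational by the proof of \ref{pgroup}. When $p=2$, $d$ is odd and $\F_4\subset k$, the proof of the main theorem shows that the only obstruction to $\Q$-rationality comes from the parities of $\langle a_P,\chi\rangle$, for $2$-subgroups $P$ and symplectic $\chi$. We have no simpler formula for these parities.

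\end{document}
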